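\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Anisotropic Navier--Stokes equations in the energy space:\\
vertical smoothing and loss of compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In models of the ocean and of the atmosphere, turbulent friction is much weaker
across the horizontal layers than along them (see \cite{Ped}). After normalizing the
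horizontal viscosity, one is led to the system
\begin{equation}\tag{$NS_\nu$}
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta_hu-\nu\partial_3^2u=-\nabla p,\\
\dv u=0,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $u=(u_h,u_3)$, $\Delta_h=\partial_1^2+\partial_2^2$, and the vertical
viscosity $\nu\in[0,1]$ is small or zero. We consider it on the torus
$\T^3=(\R/2\pi\mathbb Z)^3$.

For $\nu=0$, the existing theory rests on a vertical regularity that is prescribed
initially and then propagated. Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}
constructed solutions for data with $s>1/2$ vertical derivatives in $L^2$, and Iftimie
\cite{If} proved their uniqueness. Scaling invariant spaces were reached in
\cite{Pa1,CZ} (see also \cite{BLZ}), and the periodic case was treated in \cite{Pa2}.
Paicu and Raugel \cite{PR} solved the problem in a bounded cylinder, for data with one
vertical derivative. Below these thresholds, Feng, Wang and Wu \cite{FWW} obtained norm
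inflation in $H^s$, $0<s\le1/2$. In two dimensions, one vertical derivative gives a global
solution \cite{LZZ}, and Demmel and Wiedemann \cite{DW} recently proved the energy
equality and weak-strong uniqueness for finite energy solutions.

Two basic features of the classical Navier--Stokes equations are absent from this theory,
and both are pointed out in \cite{PR}. First, the energy inequality gives no compactness
in $x_3$, so that it is not known whether Leray's construction produces weak solutions
(see also \cite{GY}). Second, the equation is regarded as having no smoothing effect in
$x_3$. The stationary solutions $(g(x_3),0,0)$, with $g\in L^2$, seem to confirm this.

In this paper, we show that both features are restored by the nonlinear term, as soon as
the vertical velocity really depends on the horizontal variables. For a $C^3$ vector
field $u$, we set
\begin{equation}\label{N}
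\cN(u)=\min_{x\in\T^3}\ \sum_{1\le|\alpha|\le3}|\partial_h^\alpha u_3(x)|,
\qquad \partial_h^\alpha=\partial_1^{\alpha_1}\partial_2^{\alpha_2},
\end{equation}
and we say that $u$ is \emph{non-degenerate} if $\cN(u)>0$. This condition is open and
dense among smooth divergence-free fields. Our results are as follows.

\begin{itemize}
\item Let $U$ be a regular solution of $(NS_0)$, of any size, with non-degenerate initial
datum, and let $\delta>0$. Then \emph{every Leray solution which starts close to $U$ in
$L^2$ is $C^\infty$ from time $\delta$ on}, on the given interval of existence of $U$.
All its derivatives are bounded \emph{uniformly in small $\nu\ge0$} (Theorem
\ref{smoothing}). No vertical regularity is required of the data.
\item In two dimensions, for a dense $G_\delta$ set of finite energy data, $(NS_0)$ has a
unique global Leray solution, and \emph{this solution is $C^\infty$ for $t>0$} (Theorem
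\ref{generic}). In three dimensions, the same smoothing holds for generic data in the
class $H^{0,1}$ used in \cite{PR} (Theorem \ref{genericH01}).
\item In general, \emph{Leray's compactness argument fails}. There are smooth solutions
starting from rest, with $\nu\to0$ and with forces converging strongly in $C_tL^q_x$ for
any prescribed finite $q$, whose weak limit does not solve the equation (Theorem
\ref{failure}). The oscillations arise in a region where $\nabla_hu_3=0$.
\end{itemize}

These results do not decide whether $(NS_0)$ has a Leray solution for \emph{every}
finite energy datum, and that question remains open. We also work only on the torus, and
do not treat the walls of the cylinder of \cite{PR}.

The linear mechanism is classical. A wave $e^{i\lambda x_3}$ carried by $u_3$ acquires
the horizontal wave number $-\lambda t\nabla_hu_3$, and is then damped by $\Delta_h$. This
is the hypoellipticity of Kolmogorov and H\"ormander \cite{Ho}, which also underlies
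enhanced dissipation by shear flows \cite{BCZ,ABN}. The closest nonlinear results known to
us are the smoothing effect for monotone Sobolev solutions of the Prandtl equation
\cite{LWX}, and the stability of the Couette flow with one-directional dissipation
\cite{DWZ}. Both concern solutions that are already regular. For a Leray solution, the
coefficient $u_3$ is merely in $H^1$ for almost every time, and a perturbation that is
small in $L^2$ can make it constant on open sets. The non-degeneracy must therefore be
recovered together with the regularity.

We do this by induction on the frequency. Suppose that the energy above a frequency
$\lambda$ is very small. Then the part of $u_3$ below $\lambda$ is smooth and
non-degenerate, and we show that it damps \emph{all} the higher frequencies at once. To
this end we use a cross term of the type employed in hypocoercivity \cite{Vi,BCZ}, but
we write it for the vertical primitive of the velocity. The resulting gain of one
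vertical derivative, together with the identity $\partial_3u_3=-\dv_hu_h$, allows us to
bound every error term by the energy. After a time which is a negative power of
$\lambda$, the same situation holds at the next frequency. These times are summable.

Section 2 contains the definitions, the auxiliary lemmas and the damping estimate. In
Section 3 we carry out the induction. Section 4 deals with generic data, and Section 5
with the counterexample to compactness.

\section{Preliminaries and auxiliary results}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of
$L^2(\T^3)$, and $\cH$ for the space of divergence-free fields in $L^2(\T^3)^3$. A field
is \emph{planar} if it has the form $(u_1(x_1,x_3),0,u_3(x_1,x_3))$. The planar fields
form a closed subspace $\cH_2$ of $\cH$, on which $(NS_\nu)$ is the two-dimensional
system. The space $H^{0,m}$ consists of the fields such that $\partial_3^ku\in L^2$ for
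$0\le k\le m$, and $L^p_vL^q_h=L^p(\T_{x_3};L^q(\T^2_{x_h}))$. We set
\[
D_\nu(u)=\|\nabla_hu\|^2+\nu\|\partial_3u\|^2 .
\]

A \emph{Leray solution} of $(NS_\nu)$ on $[0,T]$ is a weakly continuous map
$u:[0,T]\to\cH$, with $D_\nu(u)\in L^1(0,T)$, which solves $(NS_\nu)$ in the sense of
distributions and satisfies
\begin{equation}\label{energy}
\|u(t)\|^2+2\int_s^tD_\nu(u)\,dt'\le\|u(s)\|^2\qquad\text{for all }t\in[s,T],
\end{equation}
for $s=0$ and for almost every $s$. We call such times $s$ \emph{admissible}. The
pressure is $p=(-\Delta)^{-1}\dv\dv(u\otimes u)$. For $\nu>0$, Leray's theorem provides
a global solution of this kind for every $u_0\in\cH$.

We shall use the classical theory of regular solutions \cite[Chapter 3]{MB}. It applies
to all $\nu\in[0,1]$, since the viscous terms commute with derivatives and have a
favourable sign. For $u_0\in\cH\cap H^m$, $m\ge4$, there is a unique maximal solution in
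$C([0,T^*);H^m)$, and
\begin{equation}\label{Hm}
\frac{d}{dt}\|u\|_{H^m}\le C_m\|\nabla u\|_{L^\infty}\|u\|_{H^m}.
\end{equation}
The time $T^*$ does not depend on $m$ and is a lower semicontinuous function of
$u_0\in H^m$. It is finite only if
$\int_0^{T^*}\|\operatorname{curl}u\|_{L^\infty}dt=\infty$. For planar solutions the
vorticity obeys the maximum principle, so that $T^*=\infty$.

We first check that non-degenerate fields are dense.

\begin{lemma}\label{dense}
Let $U_0\in\cH$ be smooth. There are arbitrarily small trigonometric polynomials
$\sigma(x_h)$, of degree at most two, such that $U_0+\sigma e_3$ is non-degenerate. If
$U_0$ is planar, $\sigma$ can be taken independent of $x_2$.
\end{lemma}

\begin{proof}
Let $E$ be the span of $\cos x$, $\sin x$, $\cos2x$, $\sin2x$. For each $x$, the map
$\sigma\mapsto(\sigma',\sigma'',\sigma''')(x)$ sends $E$ onto $\R^3$. In the planar case,
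the equations $\partial_1^k(U_{0,3}+\sigma)=0$, $k=1,2,3$, therefore define a submanifold
of $E\times\T^2$ of dimension $3$. Its projection on the four-dimensional space $E$ has
measure zero. In the general case we take $\sigma=\sigma_1(x_1)+\sigma_2(x_2)$, with
$\sigma_i\in E$. The six equations $\partial_i^k(U_{0,3}+\sigma)=0$, $i=1,2$, $k=1,2,3$,
define a submanifold of $E^2\times\T^3$ of dimension $5<8$, and we conclude in the same
way.
\end{proof}

The next lemma is the usual weak-strong stability estimate.

\begin{lemma}\label{stab}
Let $U\in C([0,T];H^4)$ solve $(NS_{\nu'})$. There is a constant $C_U$ such that every
Leray solution $u$ of $(NS_\nu)$ on $[0,T']$, $T'\le T$, satisfies
\[
\sup_{[0,T']}\|u-U\|^2+\int_0^{T'}D_\nu(u-U)\,dt
\le C_U\big(\|u(0)-U(0)\|^2+|\nu-\nu'|^2\big).
\]
\end{lemma}

\begin{proof}
Let $y=u-U$. We use $U$ as a test function in the equation for $u$, and combine the
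result with \eqref{energy} and the energy identity for $U$. This gives
\[
\|y(t)\|^2+2\int_0^tD_\nu(y)\le\|y(0)\|^2-2\int_0^t(y\cdot\nabla U,y)
+2(\nu-\nu')\int_0^t(\partial_3^2U,y).
\]
The Gronwall lemma concludes the proof.
\end{proof}

The following propagation result is needed only for Theorem \ref{genericH01}. Its first
step extends the $H^{0,2}$ estimate of \cite{PR}.

\begin{lemma}\label{persist}
Let $u$ be a smooth solution of $(NS_0)$ on $[0,T)$, $T<\infty$, such that
$u\in L^\infty(0,T;H^{0,1})$ and $\nabla_hu\in L^2(0,T;H^{0,1})$. Then $u$ extends
smoothly beyond $T$.
\end{lemma}

\begin{proof}
Let $m\ge2$. Since $\partial_3u_3=-\dv_hu_h$, the Leibniz formula gives
\begin{align*}
\frac12\frac d{dt}\|\partial_3^mu\|^2+\|\nabla_h\partial_3^mu\|^2
&\le C\sum_{a=0}^{m-1}\int|\partial_3^a\nabla_hu|\,|\partial_3^{m-a}u|\,|\partial_3^mu|\,dx\\
&\le C\|\nabla_hu\|_{H^{0,m-1}}\|u\|_{H^{0,m}}
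\big(\|u\|_{H^{0,m}}+\|\nabla_hu\|_{H^{0,m}}\big).
\end{align*}
Here we have placed the three factors in $L^\infty_vL^2_h$, $L^2_vL^4_h$, $L^2_vL^4_h$
if $a\le m-2$, and in $L^2$, $L^\infty_vL^4_h$, $L^2_vL^4_h$ if $a=m-1$. We have then
used the Ladyzhenskaya inequality in $x_h$. By induction and the Gronwall lemma,
$u\in L^\infty(0,T;H^{0,m})$ and $\nabla_hu\in L^2(0,T;H^{0,m})$ for every $m$.

We now regard $u$ as a function of $x_h$ with values in the algebra $Y=H^2(\T_{x_3})$.
The function $h=\|u\|^4_{L^4(\T^2;Y)}+\|\partial_3u\|^4_{L^4(\T^2;Y)}$ is integrable on
$(0,T)$. Taking the $H^{0,2}$ inner product of the equation with $-\Delta_hu$, and using
the Ladyzhenskaya inequality again, we get
\[
\frac d{dt}\|\nabla_hu\|^2_{H^{0,2}}+\frac12\|\Delta_hu\|^2_{H^{0,2}}
\le Ch\,\big(1+\|\nabla_hu\|^2_{H^{0,2}}\big).
\]
Hence $\Delta_hu\in L^2(0,T;H^{0,2})$. The Brezis--Gallou\"et inequality in $x_h$ gives
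\[
\|\nabla u\|_{L^\infty}\le C\big(1+\|u\|_{H^{0,2}}+\|\Delta_hu\|_{H^{0,2}}\big)
\log(e+\|u\|_{H^4}).
\]
By \eqref{Hm}, all the Sobolev norms of $u$ thus remain bounded.
\end{proof}

We now introduce the frequency decomposition. Let $\varphi:[0,\infty)\to[0,1]$ be smooth,
equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $j\ge1$, we set
\[
\lambda_j=4^j,\qquad S_j=\varphi(|D|/\lambda_j),\qquad Q_j=\mathrm{Id}-S_j .
\]
We have $S_{j+1}S_j=S_j$ and $Q_{j+1}Q_j=Q_{j+1}$. Moreover, $Q_{j+1}$ annihilates any
product of two functions in the range of $S_j$. If $u$ is a Leray solution and $I$ is a
time interval, we set
\[
\cE_j(I)=\sup_{t\in I}\|Q_ju(t)\|^2+\int_ID_\nu(Q_ju)\,dt .
\]
Let $M\ge1$ and $c_0>0$ be given. We say that $u$ satisfies $(H_j)$ on $I$ if $|I|\le1$
and if, for all $t\in I$,
\begin{equation}\tag{$H_j$}
\|S_ju(t)\|_{H^6}\le M,\qquad\cN(S_ju(t))\ge c_0,\qquad\|Q_ju(t)\|\le\lambda_j^{-7}.
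\end{equation}
Recall that $H^6\subset C^4$. In the rest of this section, we write
\[
v=S_ju,\qquad w=Q_ju,\qquad\lambda=\lambda_{j+1},
\]
and the constants $C$ depend only on $M$ and $c_0$. In particular, they do not depend on
$j$ or on $\nu$.

We first bound the flux of energy towards high frequencies, by a commutator computation
in the spirit of \cite{CET}.

\begin{lemma}\label{flux}
Let $u$ be a Leray solution of $(NS_\nu)$ satisfying $(H_j)$ on $I$. If $s\in I$ is
admissible, then, for all $t\ge s$ in $I$,
\[
\|Q_{j+1}u(t)\|^2+2\int_s^tD_\nu(Q_{j+1}u)\le\|Q_{j+1}u(s)\|^2+C\int_s^t\|Q_ju\|^2 .
\]
\end{lemma}

\begin{proof}
Let $P=\mathrm{Id}-Q_{j+1}^2=2S_{j+1}-S_{j+1}^2$. This operator involves only finitely
many Fourier modes, so the equation gives
\[
\frac d{dt}(u,Pu)=-2\big(D_\nu(u)-D_\nu(Q_{j+1}u)\big)+2\Pi,
\qquad\Pi=(u\cdot\nabla Pu,u).
\]
We integrate this identity and subtract it from \eqref{energy}. It then suffices to show
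that $|\Pi|\le C\|w\|^2$.

Since $Pu=v+Pw$ and $\dv u=0$, we have
$\Pi=(u\cdot\nabla v,w-Pw)+(u\cdot\nabla Pw,w)$. As $P(v\cdot\nabla v)=v\cdot\nabla v$,
this becomes
\[
\Pi=(w\cdot\nabla v,w-Pw)+(v\cdot\nabla Pw,w)+(w\cdot\nabla Pw,w).
\]
The first term is bounded by $C\|\nabla v\|_{L^\infty}\|w\|^2$. The second one equals
$\frac12([v\cdot\nabla,P]w,w)$. The operator $P$ is the convolution with
$k_\lambda=\lambda^3k(\lambda\,\cdot)$, where $k$ is a fixed Schwartz function, and
\[
[v\cdot\nabla,P]w(x)=\int_{\R^3}\nabla k_\lambda(y)\cdot\big(v(x)-v(x-y)\big)\,w(x-y)\,dy .
\]
So the second term obeys the same bound. The third one is at most
$\|\nabla Pw\|_{L^\infty}\|w\|^2\le C\lambda^{5/2}\|w\|^3\le C\|w\|^2$.
\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}\label{damping}
Let $u$ be a Leray solution of $(NS_\nu)$, $0\le\nu\le1$, satisfying $(H_j)$ on $I$.
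Then
\[
\int_I\|Q_{j+1}u\|^2\,dt\le C\lambda_{j+1}^{-1/24}\,\cE_j(I).
\]
\end{proposition}

\begin{proof}
We write $\cE=\cE_j(I)$, and we denote by $\|\cdot\|_I$ the norm of $L^2(I\times\T^3)$.

\medskip\noindent\emph{Step 1: reductions.}
If $\nu\ge1/\lambda$, then
$\|Q_{j+1}u\|^2\le\lambda^{-2}\|\nabla w\|^2\le\lambda^{-1}D_\nu(w)$, and we are done.
From now on we assume that $\nu<1/\lambda$.

The divergence-free condition gives $\|\nabla w_3\|\le C\|\nabla_hw\|$. Since the
frequencies of $w$ are at least $\lambda/4$, it follows that
\begin{equation}\label{w3}
\|w_3\|\le C\lambda^{-1}\|\nabla_hw\|,\qquad
\|w_3\|_{L^\infty_vL^2_h}\le C\|\nabla_hw\| .
\end{equation}
The first inequality settles the vertical component. Let
\[
\kappa=\lambda^{1/6},\qquad\Lambda=\varphi(|D_h|/\kappa),\qquad\Gamma=\Lambda Q_{j+1}.
\]
We have $\|(\mathrm{Id}-\Lambda)Q_{j+1}u\|_I^2\le\kappa^{-2}\cE$. It thus remains to
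estimate $\phi=\Gamma u_i=\Gamma w_i$, for $i=1,2$.

The symbol of $\Gamma$ is supported in the set
\begin{equation}\label{supp}
|\xi_h|\le2\kappa,\qquad|\xi_3|\ge\lambda/2 .
\end{equation}
We can therefore define $\psi=\partial_3^{-1}\phi$, and
\begin{equation}\label{psi}
\|\nabla_h\psi\|+\|\Delta_h\psi\|\le C\kappa^2\lambda^{-1}\|w\|=C\lambda^{-2/3}\|w\| .
\end{equation}

\medskip\noindent\emph{Step 2: a transport equation for $\psi$.}
Let $b=v_3$. We apply $\partial_3^{-1}\Gamma$ to the $i$-th equation of $(NS_\nu)$. Since
$u_3u_i=bv_i+bw_i+w_3u_i$ and $\Gamma(bv_i)=0$, we obtain
\begin{equation}\label{transport}
\partial_t\psi+b\,\partial_3\psi=g,
\end{equation}
where
\[
g=[b,\Gamma]w_i-\Gamma(w_3u_i)+\nu\partial_3\phi+\Delta_h\psi
-\partial_3^{-1}\Gamma\big(\dv_h(u_hu_i)+\partial_ip\big).
\]
We estimate these five terms in turn.

We have $[b,\Gamma]=[b,\Lambda]Q_{j+1}-\Lambda[b,S_{j+1}]$. The kernel representation of
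these commutators gives
\[
\|[b,\Gamma]w_i\|\le C\kappa^{-1}\|\nabla b\|_{L^\infty}\|w\|\le C\lambda^{-1/6}\|w\| .
\]
For the second term, we use the Bernstein inequality from $L^1_h$ to $L^2_h$, together
with \eqref{w3} and $(H_j)$:
\[
\|\Gamma(w_3u_i)\|\le\|v\|_{L^\infty}\|w_3\|+C\kappa\|w_3\|_{L^\infty_vL^2_h}\|w\|
\le C\lambda^{-1}\|\nabla_hw\| .
\]
The third term is at most $\nu^{1/2}D_\nu(w)^{1/2}\le\lambda^{-1/2}D_\nu(w)^{1/2}$. The
fourth one is controlled by \eqref{psi}.

In the last term, pressure included, we may replace $u\otimes u$ by
$u\otimes u-v\otimes v$, because $\Gamma(v\otimes v)=0$. Moreover,
\begin{equation}\label{L1}
\|u\otimes u-v\otimes v\|_{L^1}\le C\|w\| .
\end{equation}
The Fourier coefficients of this term are thus bounded by $C|\xi_h||\xi_3|^{-1}\|w\|$ on
the set \eqref{supp}, and they vanish elsewhere. Its $L^2$ norm is consequently at most
$C\kappa^2\lambda^{-1/2}\|w\|=C\lambda^{-1/6}\|w\|$. Altogether, since $|I|\le1$,
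\begin{equation}\label{g}
\|g\|_I\le C\lambda^{-1/6}\cE^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 3: the cross term.}
Let $B=\nabla_hb$. If $\mathbb P$ denotes the Leray projector, we have
\[
\partial_tv=(\Delta_h+\nu\partial_3^2)v-S_j\mathbb P\dv(v\otimes v)
-S_j\mathbb P\dv(u\otimes u-v\otimes v).
\]
By $(H_j)$ and \eqref{L1}, $\|\partial_tv\|_{H^3}\le C+C\lambda^{11/2}\|w\|\le C$. Hence
$b$, $B$, $\nabla B$ and $\partial_tB$ are bounded by $C$. We introduce
\[
J(t)=\int_{\T^3}(B\cdot\nabla_h\psi)\,\partial_3\psi\,dx .
\]
By \eqref{psi}, $|J|\le C\lambda^{-2/3}\cE$. In the sense of distributions in time,
\[
J'=\int(\partial_tB\cdot\nabla_h\psi)\,\phi\,dx-\int\partial_t\psi\,L\,dx,
\]
where
\[
L=\dv_h(B\phi)+\partial_3(B\cdot\nabla_h\psi)
=(\dv_hB)\phi+2B\cdot\nabla_h\phi+\partial_3B\cdot\nabla_h\psi .
\]
Indeed, this formula holds for the finite Fourier truncations of $\psi$. It passes to the
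limit because $\partial_t\psi$, $\nabla_h\psi$, $\phi$ and $\nabla_h\phi$ belong to
$L^2(I\times\T^3)$.

We now substitute $\partial_t\psi=g-b\phi$. We notice that
\[
\int b\phi\big((\dv_hB)\phi+2B\cdot\nabla_h\phi\big)\,dx
=\int b\,\dv_h(B\phi^2)\,dx=-\|B\phi\|^2 .
\]
This yields the identity
\[
\|B\phi\|^2=-J'+\int\big((\partial_tB+b\,\partial_3B)\cdot\nabla_h\psi\big)\phi\,dx
-\int gL\,dx .
\]
We integrate it over $I$. Since $\|L\|_I\le C\cE^{1/2}$, the estimates \eqref{psi} and
\eqref{g} give
\begin{equation}\label{Bphi}
\|B\phi\|_I^2\le C\lambda^{-1/6}\cE .
\end{equation}

\medskip\noindent\emph{Step 4: use of the non-degeneracy.}
Let $a=\partial_h^\alpha b$, with $1\le|\alpha|\le2$, and let $l\in\{1,2\}$. Since $b$ is
bounded in $C^4$, an integration by parts gives
\[
\|(\partial_la)\phi\|_I^2=-\int_I\!\int a\,\partial_l\big((\partial_la)\phi^2\big)\,dx\,dt
\le C\|a\phi\|_I\big(\|\phi\|_I+\|\nabla_h\phi\|_I\big)\le C\|a\phi\|_I\,\cE^{1/2}.
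\]
Starting from \eqref{Bphi}, we find that $\|(\partial_h^\alpha b)\phi\|_I^2$ is at most
$C\lambda^{-1/12}\cE$ for $|\alpha|=2$, and at most $C\lambda^{-1/24}\cE$ for
$|\alpha|=3$. As $\cN(v)\ge c_0$, we conclude that
$\|\phi\|_I^2\le C\lambda^{-1/24}\cE$. The proposition is proved.
\end{proof}

\section{Regularization of finite energy solutions}

We can now prove the main result.

\begin{theorem}\label{smoothing}
Let $U\in C([0,T];H^9)$ be a solution of $(NS_0)$ such that $U(0)$ is non-degenerate, and
let $0<\delta<T$. There exist $\eta>0$ and constants $K_m$, $m\ge0$, depending only on $U$
and $\delta$, with the following property. Let $0\le\nu\le\eta$ and $\delta<T'\le T$, and
let $u$ be any Leray solution of $(NS_\nu)$ on $[0,T']$ such that
\[
\|u(0)-U(0)\|_{L^2}\le\eta .
\]
Then $u\in C^\infty([\delta,T']\times\T^3)$ and
\[
\sup_{\delta\le t\le T'}\|u(t)\|_{H^m}\le K_m\qquad\text{for all }m\ge0 .
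\]
\end{theorem}

\begin{proof}
By continuity, there are $c_0>0$ and $0<T_0\le\min(1,T)$ such that $\cN(U(t))\ge2c_0$ on
$[0,T_0]$. Decreasing $\delta$ if necessary, we may assume that $\delta<T_0$. We set
\[
T_1=\min(T_0,T'),\qquad M=1+\sup_{[0,T]}\|U\|_{H^6},\qquad\tau_j=\lambda_j^{-1/48}.
\]
In this proof, the constants $C$ depend only on $U$. We shall first choose a large integer
$j_0$, and then choose $\eta$ small in terms of $j_0$.

We require that $\sum_{j\ge j_0}\tau_j\le\delta/2$. We define $t_{j_0}=t_{j_0+1}=0$ and
$t_{j+1}=t_j+\tau_j$ for $j>j_0$. We claim that
\begin{equation}\label{claim}
e_j:=\cE_j([t_j,T_1])\le\lambda_j^{-14}\qquad\text{for all }j\ge j_0 .
\end{equation}

We have $\|Q_jU\|_{H^1}\le C\lambda_j^{-8}$. Lemma \ref{stab} therefore gives
$e_j\le C\lambda_j^{-16}+C\eta^2$. So \eqref{claim} holds for $j=j_0$ and $j=j_0+1$, if
$j_0$ is large and $\eta$ is small.

Now let $j>j_0$, and assume that \eqref{claim} holds at the levels $j_0,\dots,j$. For
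$j_0\le k\le j$, we write
\[
S_ku-U=S_{j_0}(u-U)-Q_{j_0}U+\sum_{i=j_0}^{k-1}S_{i+1}Q_iu .
\]
On the interval $I=[t_j,T_1]$, this implies that
\[
\|S_ku-U\|_{H^6}\le C\lambda_{j_0}^6\eta+C\lambda_{j_0}^{-3}
+C\sum_{i\ge j_0}\lambda_i^6\lambda_i^{-7}
\le C\lambda_{j_0}^6\eta+C\lambda_{j_0}^{-1}.
\]
The right-hand side does not depend on $j$ or $k$, and it is as small as we wish for $j_0$
large and $\eta$ small. Hence $u$ satisfies $(H_{j-1})$ and $(H_j)$ on $I$, with the
constants $M$ and $c_0$ fixed above.

Proposition \ref{damping}, applied at the level $j-1$, gives
\[
\int_I\|Q_ju\|^2\,dt\le C\lambda_j^{-1/24}e_{j-1}.
\]
Consequently there is an admissible time $s\in(t_j,t_{j+1})$ such that
\[
\|Q_{j+1}u(s)\|^2\le\|Q_ju(s)\|^2\le C\tau_j^{-1}\lambda_j^{-1/24}e_{j-1}.
\]
Applying Lemma \ref{flux} from this time $s$, we obtain
\begin{equation}\label{rec}
e_{j+1}\le C\lambda_j^{-1/48}e_{j-1}.
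\end{equation}
If $j_0$ is so large that $C\lambda_{j_0}^{-1/48}\le16^{-14}$, then
$e_{j+1}\le\lambda_{j+1}^{-14}$. This proves \eqref{claim}.

The inequality \eqref{rec} is now known for all $j>j_0$, and its coefficient tends to
zero. Thus $e_j$ decays faster than any power of $\lambda_j$. It follows that
\[
\sup_{\delta/2\le t\le T_1}\|u(t)\|_{H^m}\le K_m'\qquad\text{for all }m,
\]
where $K_m'$ depends only on $U$, $\delta$ and $m$. In particular, these constants are
unchanged if we decrease $\eta$.

It remains to reach the time $T'$. Let $s\in(\delta/2,\delta)$ be admissible. By Lemma
\ref{stab}, $u$ coincides with the smooth solution of $(NS_\nu)$ issued from $u(s)$, as
long as both exist. As long as $\|\nabla(u-U)\|_{L^\infty}\le1$, the inequality
\eqref{Hm} bounds $\|u\|_{H^m}$ by a constant $K_m$ independent of $\eta$ and $\nu$. On
the other hand, at the time $s$ and whenever these bounds hold,
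\[
\|\nabla(u-U)\|_{L^\infty}\le C\|u-U\|^{1/4}\|u-U\|_{H^4}^{3/4}
\le C(1+K_4'+K_4)\,\eta^{1/4}.
\]
This is less than $1/2$ if $\eta$ is small. By continuity, the bounds persist up to $T'$.
The smoothness in time follows from the equation.
\end{proof}

Taking $u=U$ in Theorem \ref{smoothing}, or combining the theorem with Lemma
\ref{dense}, we obtain the following consequences.

\begin{corollary}
1) If $u_0\in\cH\cap H^9$ is non-degenerate, the solution of $(NS_0)$ is $C^\infty$ on
$(0,T^*)\times\T^3$.

2) There is a dense open subset of $\cH$ with the following property. For every $u_0$ in
this set, there is a non-empty open time interval on which all the Leray solutions of
$(NS_\nu)$ with datum $u_0$ and $\nu$ small are bounded in $C^\infty$. On this interval,
each of their weak limits as $\nu\to0$ is a classical solution of $(NS_0)$.
\end{corollary}

\begin{remark}
The non-degeneracy cannot be omitted. Indeed, the solutions $(g(x_3),0,0)$ can be
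arbitrarily close to $U=0$ in any fixed Sobolev norm without ever becoming smooth. On the
other hand, it is required only at $t=0$. No attempt has been made to optimize the
exponents.
\end{remark}

\section{The case of generic initial data}

For $T>0$, we denote by $\cR_T$ the closure in $\cH$ of the set of smooth data whose smooth
solution of $(NS_0)$ exists on $[0,T]$. It is a complete metric space which contains
$\cH_2$.

\begin{theorem}\label{generic}
1) There is a dense $G_\delta$ subset of $\cH_2$ such that, for every $u_0$ in this set,
$(NS_0)$ has exactly one Leray solution $u$ on $[0,\infty)$, and
\[
u\in C([0,\infty);L^2)\cap C^\infty((0,\infty)\times\T^3).
\]
As $\nu\to0$, the Leray solutions of $(NS_\nu)$ with datum $u_0$ converge to $u$ in $L^2$,
uniformly on bounded time intervals, and in $C^\infty$ on compact subsets of $\{t>0\}$.

2) For every $T>0$, the same conclusions hold on $[0,T]$ for all $u_0$ in a dense
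$G_\delta$ subset of $\cR_T$.
\end{theorem}

In this statement, existence and uniqueness come from Lemma \ref{stab} and a classical
category argument (compare \cite[Chapter 4]{Lions} for the Euler equations). The new
information is the smoothness.

\begin{proof}
We begin with 2). Let $\mathcal D$ be the set of smooth non-degenerate data whose solution
$U$ exists on $[0,T]$. By Lemma \ref{dense} and the lower semicontinuity of $T^*$, it is
dense in $\cR_T$. We set
\[
\|y\|_{X_T}^2=\sup_{[0,T]}\|y\|^2+\int_0^T\|\nabla_hy\|^2dt .
\]
For $U(0)\in\mathcal D$ and $k\ge2$, let $\eta(U,k)$ be given by Theorem \ref{smoothing}
with $\delta=T/k$. By Lemma \ref{stab}, we may decrease $\eta(U,k)$ so that every Leray
solution $u$ on $[0,T]$ covered by that theorem also satisfies $\|u-U\|_{X_T}\le1/k$. Let
$G_k$ be the union of the open balls of $\cR_T$ with centre $U(0)\in\mathcal D$ and radius
$\eta(U,k)$. By Baire's theorem, $G=\bigcap_kG_k$ is a dense $G_\delta$ set.

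Let $u_0\in G$. For each $k$, let $U^k$ be a solution whose ball in $G_k$ contains $u_0$.
Let $u^\nu$, $\nu>0$, be Leray solutions with datum $u_0$. For $\nu$ small, we have
$\|u^\nu-U^k\|_{X_T}\le1/k$. Hence $\|U^k-U^l\|_{X_T}\le1/k+1/l$, so that $U^k$ and
$u^\nu$ converge in $X_T$ to one and the same limit $u\in C([0,T];L^2)$. We can pass to
the limit in the equation and in the energy identity satisfied by $U^k$. Thus $u$ is a
Leray solution of $(NS_0)$ with datum $u_0$.

Any other such solution is also within $1/k$ of $U^k$ for all $k$, and hence equals $u$.
Finally, Theorem \ref{smoothing} bounds $u$, and $u^\nu$ for small $\nu$, in every $H^m$
on $[T/k,T]$. The smoothness of $u$ follows, and the convergence in $C^\infty$ is obtained
by interpolation.

To prove 1), we take for $\mathcal D$ the set of smooth planar non-degenerate data. It is
dense in $\cH_2$, and the corresponding solutions are global. We then repeat the argument,
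using the interval $[0,k]$ and $\delta=1/k$ in the definition of $G_k$.
\end{proof}

\begin{remark}
In three dimensions we obtain the following alternative, for each $T>0$. Either generic
finite energy data have a unique Leray solution on $[0,T]$, which is $C^\infty$ for $t>0$,
or there is a ball of $\cH$ in which \emph{every} smooth datum leads to a singularity no
later than $T$.
\end{remark}

We next consider the class of solutions used in \cite{PR}. On the torus, such solutions
exist locally in time for all divergence-free data in $H^{0,1}$ (see \cite{Pa2}).

\begin{theorem}\label{genericH01}
There is a dense $G_\delta$ subset $G$ of $\cH\cap H^{0,1}$ such that every solution of
$(NS_0)$ with datum in $G$, and with
\[
u\in L^\infty(0,T;H^{0,1}),\qquad\nabla_hu\in L^2(0,T;H^{0,1}),
\]
belongs to $C^\infty((0,T]\times\T^3)$.
\end{theorem}

\begin{proof}
For each smooth non-degenerate datum, we fix $T_U>0$ such that its solution $U$ exists on
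$[0,T_U]$. Let $\eta(U,k)$ be given by Theorem \ref{smoothing} with
$\delta=\min(1/k,T_U/2)$. Let $G_k$ be the union of the sets
\[
\{u_0\in\cH\cap H^{0,1}:\ \|u_0-U(0)\|<\eta(U,k)\}.
\]
It is open, and it is dense by Lemma \ref{dense}. We take $G=\bigcap_kG_k$.

A solution $u$ as in the statement belongs to $L^2(0,T;H^1)\cap L^4((0,T)\times\T^3)$. It
therefore satisfies the energy equality between any two times, and is a Leray solution.
If $u(0)\in G$, Theorem \ref{smoothing} provides times $\delta_k\to0$ at which $u$ is
smooth. By Lemmas \ref{stab} and \ref{persist}, $u$ remains smooth on $[\delta_k,T]$.
\end{proof}

\section{Loss of compactness in the degenerate case}

In this section we add a force to $(NS_\nu)$. For fixed $\nu>0$, the following fact is the
core of Leray's construction: if the data converge strongly in $L^2$ and the forces
converge strongly in $L^1_tL^2_x$, then every weak limit of solutions is a solution. We
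show that it is false without vertical viscosity.

Oscillating sequences of this nature go back to DiPerna and Majda \cite{DM}, but there the
oscillations are present in the data. Here they are amplified from zero by a flow which is
singular at $t=0$, an idea that we borrow from \cite{ABC}.

\begin{theorem}\label{failure}
Let $2\le q<\infty$. There exist positive numbers $\nu_n\to0$ and smooth planar fields
$u_n$, $f_n$ on $[0,1]\times\T^3$ such that
\[
\partial_tu_n+u_n\cdot\nabla u_n-\Delta_hu_n-\nu_n\partial_3^2u_n=f_n,\qquad
\dv u_n=0,\qquad u_n(0)=0,
\]
and with the following properties. The forces $f_n$ converge strongly in $C([0,1];L^q)$ to
a limit $f$. The fields $u_n$ converge weakly in $L^2((0,1)\times\T^3)$ to a field $u$
which is not a distributional solution of $(NS_0)$ with force $f$, for any pressure. The
same statement holds with $\nu_n=0$.
\end{theorem}

\begin{proof}
We write $\mathcal L(u)=\partial_tu+u\cdot\nabla u-\Delta_hu$ and
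$\nabla^\perp=(\partial_3,0,-\partial_1)$.

\medskip\noindent\emph{Step 1: the profile.}
Let $a(X)=\exp(-1/(1-X^2))$ for $|X|<1$, and $a(X)=0$ otherwise. On $(-1,1)$, the function
$a''/a=(6X^4-2)/(1-X^2)^4$ is bounded from below. We fix $\gamma\ge1$ such that
$a''/a+\gamma-\frac12\ge1$, and we set
\[
c=q(2\gamma+2),\qquad c'=c+\tfrac12,\qquad A(X)=e^{-c'X^2/2}a(X).
\]
Since $Xa'\le0$, we have on $(-1,1)$
\[
V:=\frac{A''+c'XA'+(c+\gamma)A}{A}=\frac{a''}a-c'X\frac{a'}a+\gamma-\frac12\ge1 .
\]
Let $\vartheta$ be a primitive of $\sqrt V$, and let $F=Ae^{i\vartheta}$. Then
\begin{equation}\label{F}
F''+c'XF'+(c+\gamma)F=i\beta F,\qquad
\beta=\vartheta''+2\vartheta'\frac{A'}A+c'X\vartheta',
\end{equation}
and $\beta$ is real. The derivatives of $\vartheta$ and $\beta$ grow at most like powers of
$1/(1-X^2)$. Hence $F$ and $\beta F$, extended by zero, are smooth on $\R$. By truncation,
we choose real functions $\beta_n\in C_c^\infty(-1,1)$ such that $|\beta_n|\le|\beta|$ and
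$\beta_nF\to\beta F$ uniformly.

\medskip\noindent\emph{Step 2: the mean flow and the oscillation.}
For $0<t\le1$ and $x\in[-\pi,\pi)^3$, we set $X=x_1/\sqrt t$ and $Z=x_3/t^c$. Let
$\zeta\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. We define
\[
u=\nabla^\perp\big(-c\,t^{-1}x_1x_3\,\zeta(X)\zeta(Z)\big).
\]
The components $u_1$ and $u_3$ are fixed smooth functions of $(X,Z)$, multiplied by
$t^{-1/2}$ and $t^{c-1}$ respectively. Hence $|\mathcal L(u)|\le Ct^{-3/2}$. In the box
$|X|,|Z|\le1$, we have $u=(-cx_1/t,\,0,\,cx_3/t)$, and therefore
\begin{equation}\label{XZ}
(\partial_t+u\cdot\nabla)X=-c'X/t,\qquad(\partial_t+u\cdot\nabla)Z=0 .
\end{equation}
Given a large number $N$, we set
\[
H=t^{-\gamma}F(X)a(Z)e^{iNZ},\qquad
W=\nabla^\perp\big(N^{-1}t^c\Im H\big),\qquad
\sigma=N^{-1}t^{c-1}\beta_n(X).
\]
Both $W$ and $\sigma e_3$ are divergence free, and $W$ is supported in the box.

Below, $O_n(1/N)$ denotes a quantity bounded by $C_n/N$, uniformly for
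$1/(2n)\le t\le1$. By \eqref{XZ}, the operators $\partial_t+u\cdot\nabla$ and $\partial_1$
produce no power of $N$ when they act on $H$ or $W$, whereas $\partial_3$ produces one. We
have
\[
W_1=\Re H+O_n(1/N),\qquad W_3=-N^{-1}t^c\Im\partial_1H,\qquad
\partial_3W_1=-Nt^{-c}\Im H+O_n(1).
\]
Together with \eqref{F} and \eqref{XZ}, these formulas give
\begin{align*}
\partial_tW+u\cdot\nabla W+W\cdot\nabla u-\Delta_hW&=t^{-1}\beta\,\Im H\;e_1+O_n(1/N),\\
\sigma\,\partial_3W&=-t^{-1}\beta_n\Im H\;e_1+O_n(1/N),\\
W\cdot\nabla W&=\tfrac12\partial_1|H|^2\,e_1+O_n(1/N).
\end{align*}
In the first line we have used that $\nabla_hu_3=0$ on the support of $W$. All the other
terms of $\mathcal L(u+W+\sigma e_3)$ which contain $\sigma$ are $O_n(1/N)$. We stress
that $|H|^2=t^{-2\gamma}A(X)^2a(Z)^2$ does not depend on $N$.

\medskip\noindent\emph{Step 3: passage to the limit.}
Let $\rho$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. With
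$r(t)=\rho(nt)$, we define
\[
u_n=\rho(2nt)\,u+r(t)\,(W+\sigma e_3),\qquad
f=\mathcal L(u)+\tfrac12\partial_1|H|^2\,e_1 .
\]
The field $u_n$ is smooth and vanishes near $t=0$. For $t\ge1/(2n)$, Step 2 gives
\begin{equation}\label{res}
\mathcal L(u_n)=\mathcal L(u)+\Big(r'\Re H+t^{-1}(r\beta-r^2\beta_n)\Im H
+\frac{r^2}2\partial_1|H|^2\Big)e_1+O_n(1/N).
\end{equation}
Each explicit term in \eqref{res} is bounded by $Ct^{-2\gamma-1}$, with $C$ independent of
$n$ and $N$, and is supported in $\{|x_3|\le2t^c\}$. The same is true of $f$, and of
$\mathcal L(u_n)$ for $t\le1/(2n)$. By the choice of $c$, all these terms have $L^q$ norm
at most $Ct$. In particular, $f\in C([0,1];L^q)$. Since $r=1$ for $t\ge1/n$, we deduce that
\[
\sup_{0\le t\le1}\|\mathcal L(u_n)-f\|_{L^q}
\le\frac Cn+C\|(\beta-\beta_n)F\|_{L^\infty}+\frac{C_n}N .
\]
We now choose $N=N_n$ so large that all the terms $O_n(1/N)$ tend to zero. Next we choose
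$0\le\nu_n\le1/n$ such that $\nu_n\|\partial_3^2u_n\|_{L^\infty}\le1/n$. Then
$f_n=\mathcal L(u_n)-\nu_n\partial_3^2u_n$ converges to $f$ in $C([0,1];L^q)$.

By the energy identity, $u_n$ is bounded in $L^\infty(0,1;L^2)$. The function $\sigma$ and
the stream function of $W$ tend to zero uniformly on compact subsets of $\{t>0\}$. Hence
$u_n$ converges weakly to $u$. Finally,
\[
f-\mathcal L(u)=\tfrac12\partial_1|H|^2\,e_1
\]
is not a gradient, because $\partial_3\partial_1|H|^2$ does not vanish identically. The
theorem is proved.
\end{proof}

\begin{remark}
In Theorem \ref{failure}, the forces depend on $n$, and we do not claim that the limit
problem has no solution. The theorem shows that Leray solutions of $(NS_0)$ cannot be
obtained from a general compactness principle which is stable under strong perturbations
of the force.
\end{remark}

\end{document}
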